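\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\rr}{\mathbf r}
\newcommand{\val}{\mathrm{val}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\opt}{\textsc{Opt}}

\title{Full Efficiency in Large Markets without Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bidders in a large market have little influence on prices. Worst-case guarantees of near-full efficiency for general valuations exploit this with the help of randomness: in participation, in supply, or in the auction itself. We show that no randomness is needed. For $n$ bidders with arbitrary monotone valuations over $m$ goods, we give a deterministic, exactly truthful auction that makes polynomially many demand and value queries. It obtains a $1-\eps$ fraction of the optimal welfare whenever every good has $(\eps^{-1}\log nm)^{O(1)}$ units. The best previous guarantee of this kind, due to Bartal, Gonen and Nisan (2003), was an $O(\log m)$-approximation. Our main tool is a hat-guessing protocol by which groups of bidders choose accurate samples of the market for one another.
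\end{abstract}

\section{Introduction}

A large market is expected to work well for a simple reason: nobody in it can move prices, so everybody may as well take prices as given. Feldman, Immorlica, Lucier, Roughgarden and Syrgkanis~\cite{FILRS} turned this idea into worst-case guarantees. Their analysis gives each bidder an approximate utility, computed as if she faced the prices that would form in her absence. It makes two concessions. The approximate utilities belong to no real auction, since the bundles demanded at those prices need not fit into the supply. They are also close to the real utilities only when the market is noisy.

Mechanism design has paid a similar price. With logarithmically many units of each good, a randomized auction can be truthful in expectation and nearly efficient~\cite{LS}. For deterministic truthful auctions and general valuations, the best approximation ratio has been $O(\log m)$ since 2003~\cite{BGN}.

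Is size alone enough to make a market efficient, or is the noise doing essential work? We ask for an auction with four properties. First, price-taking should be exactly optimal for every bidder. Second, the outcome should be feasible and nearly efficient on every valuation profile, with no prior and no coins. Third, valuations should be unrestricted, yet bidders should answer only polynomially many queries. Finally, a market should count as large even when the supply of each good is far below the number of goods and the number of bidders.

\subsection{Summary of Results}

We show that all four properties can be had at once.

\textbf{General Combinatorial Auctions.}
Suppose that each of $m$ goods has at least $(\eps^{-1}\log nm)^{C}$ units, where $C$ is an absolute constant. Our main result (Theorem~\ref{thm:main}) is a deterministic truthful auction that obtains a $1-\eps$ fraction of the optimal welfare with polynomially many queries. Each bidder faces item prices and a price for the bundle of all goods, or only the latter. These prices are computed from the other bidders alone, and she takes her favorite option. Valuations may have arbitrary complementarities and arbitrary magnitudes. The result extends to unequal supplies and multi-unit demand, which is the model of~\cite{FILRS} (Corollary~\ref{cor:multi}).

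\textbf{Blind Sampling.}
The auction rests on a combinatorial theorem (Theorem~\ref{thm:blind}). Each of several players has a private set of bad seeds, making up a small fraction of a pool of $R$ seeds. She sees every bad set except her own, and must name a short list of seeds. We show that $(\log\log R)^{O(1)}$ players can do this deterministically so that, on average, only a small fraction of each list is bad for its owner.

\medskip
\noindent\textbf{Discussion of Results.}
To our knowledge, no deterministic truthful auction with polynomial communication was known to achieve even a constant approximation for general valuations and polylogarithmic supply. Our supply bound is polynomial in the $O(\eps^{-2}\log m)$ units used by randomized auctions, provided $n$ is polynomial in $m$. The number of goods may be as large as $2^{B^{c}}$ for supply $B$ and an absolute constant $c>0$. By comparison, the quantitative bounds of~\cite{FILRS} need supply polynomial in $m$ and in the ratio of the largest value to the smallest.

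The result has limits. It is a theorem about queries and communication: the auctioneer's own computation is exponential. The constant $C$ is very large, and the auction is not simple. Also, the guarantee concerns truthful play, whereas price of anarchy bounds cover all equilibria.

\subsection{Our Techniques}

The obvious plan is to post to each bidder the market-clearing prices of the others. This is truthful, but it is not feasible.

\medskip\noindent\textbf{Example.} (Price-takers pile up) There are $B$ units of each of $m$ goods, and $mB$ unit-demand bidders who value every good at $1$. Under any anonymous rule all bidders face the same prices. If they break ties in the same way, then either nobody buys or a single good is demanded $mB$ times. \hfill$\blacksquare$\medskip

One can stop the pile-up by serving bidders in order and raising the prices of goods that sell quickly. Now, however, a late bidder's report moves the prices of the early bidders, hence their purchases, hence her own prices. Approximate stability does not help, because a tiny change of prices can change a demanded bundle completely. Bidders who share a price process must agree \emph{exactly} on its inputs.

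The input we use is a \emph{forecast} of how a good allocation consumes each good along the order of the bidders. Given an accurate forecast, exponential prices are nearly efficient (Section~\ref{sec:forecast}). A forecast can be computed from a few small samples of bidders, and then everybody outside the samples agrees on it exactly. A random choice of samples would be accurate. For any fixed choice, there is a valuation profile on which it is not.

We therefore split the bidders into blocks and let the other blocks choose the samples of each block, by blind sampling. This needs each block to know which choices are bad for the others. Yet accuracy depends on the whole market, the observing block included. We remove this dependence by averaging over several \emph{economies}, each of which omits a few blocks. A nearly complete graph made of induced matchings~\cite{AMS} arranges the economies in groups, so that each block in a group is absent from the economies of all its partners.

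Two difficulties remain. Sampled bidders cannot use a forecast that they influence, and they may hold all of the value. We serve them using further samples, in polylogarithmically many levels. Bidders must also agree on the blocks and on which samples turned out to be accurate. These are polylogarithmically many comparisons of stable numbers with a threshold. We let the threshold rise along the order of the bidders, so that each comparison is close for only a small share of the value, and we turn that share away.

\subsection{Related Work}

The efficiency of large noisy auctions goes back to Swinkels~\cite{Swinkels}. Price of anarchy bounds for large markets appear in~\cite{FILRS} and in Cole and Tao~\cite{CT}, and recently for first-price auctions with independent values in~\cite{HSV}. Azevedo and Budish~\cite{AB} study mechanisms that are truthful in the limit. Joint differential privacy gives randomized mechanisms that are approximately truthful~\cite{HHRW}.

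Closest to our result is the posted-price auction of Bartal, Gonen and Nisan~\cite{BGN}. Lavi and Swamy~\cite{LS} obtain $1-\eps$ with truthfulness in expectation, and Krysta and V\"ocking~\cite{KV} give universally truthful online mechanisms. For single-minded bidders and logarithmic supply, deterministic truthful mechanisms reach the ratios $e$~\cite{BKV} and $e/(e-1)$~\cite{AGG}. The case of a constant number of goods is treated in~\cite{KTV}. With one unit per good, the known deterministic guarantees are much weaker; see~\cite{Qiu} for a recent account.

The link between hat guessing and deterministic auctions is due to Aggarwal et al.~\cite{AFGHIS}, and was developed in~\cite{BNW}. Those works derandomize revenue guarantees for single-parameter bidders. We use Erd\H{o}s's tournaments~\cite{Erdos}, a graph of Alon, Moitra and Sudakov~\cite{AMS}, and Newman's method of shrinking a sample space~\cite{Newman}. Exponential prices come from online packing~\cite{AAP,AD,GM}, and Ghuge, Singla and Wang~\cite{GSW} steer them with a sample. Lemma~\ref{lem:forecast} is a variant of these arguments. Our agreement step borrows from consensus estimates~\cite{GH}, sample-and-aggregate~\cite{NRS} and propose-test-release~\cite{DL}, all of which use randomness.

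\section{Preliminaries: Menus, Queries and Fractional Allocations}

There are $n\ge2$ bidders and a set $M$ of $m\ge2$ goods, with $B$ units of each. Bidder $i$ has a monotone valuation $v_i:2^M\to\mathbb Z_{\ge0}$ with $v_i(\emptyset)=0$, and quasilinear utility. An allocation gives each bidder a bundle. It is feasible if each good lies in at most $B$ bundles.

A \emph{fractional allocation} $x$ consists of numbers $x_{i,S}\ge0$ with $\sum_S x_{i,S}\le1$ for each $i$. We write
\[
x_{ij}=\sum_{S\ni j}x_{i,S},\qquad \val_i(x)=\sum_S x_{i,S}\,v_i(S),\qquad \val(x)=\sum_i\val_i(x).
\]
It has \emph{supply} $B$ if $\sum_i x_{ij}\le B$ for every $j$. Let $\opt^*$ be the largest value of a fractional allocation of supply $B$. This is at least the optimal welfare.

A \emph{value query} returns $v_i(S)$. A \emph{demand query} at item prices $p$ returns a bundle maximizing $v_i(S)-\sum_{j\in S}p_j$, with ties broken by a fixed rule. An optimal fractional allocation can be found with polynomially many queries, by running the ellipsoid method on the dual program~\cite{NS}. The same holds if we cap the total value of each of several disjoint groups of bidders. Indeed, the dual constraints become $u_i+\sum_{j\in S}p_j\ge(1-y)v_i(S)$, where $y$ is the multiplier of $i$'s cap, and one query of each type separates them. We always use this procedure, so a solution depends only on the bidders who take part in the program.

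Suppose each bidder receives her favorite option from a \emph{menu} of priced bundles that is computed from $v_{-i}$ and contains the empty bundle at price zero. Then the mechanism is truthful and individually rational. As usual, this means that truth-telling is dominant in the direct mechanism and is an ex post equilibrium of the query protocol.

In the proofs, $1/\eps\ge10$ is an integer and $\lambda=\eps^{-1}\lceil\log_2 nm\rceil$. An \emph{interval} is a set of consecutive bidders.

\section{Blind Sampling}\label{sec:blind}

Lists may contain repeated entries throughout.

\begin{defn}[Blind sampler]
An $(R,\rho)$-blind sampler for $P_0$ players, with list length $N$, maps sets $X_1,\dots,X_{P_0}\subseteq[R]$ to lists $\Lambda_1,\dots,\Lambda_{P_0}\in[R]^N$ so that the following hold.
\begin{enumerate}
\item \textbf{(Blindness)} $\Lambda_b$ does not depend on $X_b$.
\item \textbf{(Accuracy)} If $|X_b|\le\rho R$ for all $b$, then the fraction of entries of $\Lambda_b$ that lie in $X_b$, averaged over $b$, is at most $2\rho$.
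\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:blind}
For all $R\ge4$ and $\rho\le1/2$ there is an $(R,\rho)$-blind sampler in which $P_0\ge1/\rho$ is a power of two and $P_0,N\le(\rho^{-1}\log_2\log_2R)^{O(1)}$.
\end{theorem}

\subsection{Main Technique: Tournaments on Induced Matchings}

The first lemma shrinks a pool to roughly the square root of its size, at the expense of one player.

\begin{lemma}\label{lem:round}
Let $s$ players hold sets $X_1,\dots,X_s\subseteq[N]$. Each can choose a list of $3s^3\lceil\sqrt N\rceil$ elements of $[N]$, as a function of the other players' sets, so that the following holds for all players $b$ except at most one: the fraction of her list that lies in $X_b$ is at most $|X_b|/N+1/s$.
\end{lemma}

We cannot simply repeat this step. After one round a player's pool depends on her partners' sets, so they can no longer see which of its entries are bad. The second lemma restores their view. A set of edges is an \emph{induced matching} if its edges are disjoint and no other edge joins their endpoints.

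\begin{lemma}[Alon, Moitra and Sudakov~\cite{AMS}]\label{lem:ams}
For every power of two $s\ge2$ there is a regular bipartite graph with $P=s^{64}$ vertices on each side and degree at least $(1-1/s)P$, whose edges are partitioned into induced matchings of size $s$.
\end{lemma}

Appendix~\ref{app:omitted} proves Theorem~\ref{thm:blind} and both lemmas. For Lemma~\ref{lem:ams} it repeats the construction of~\cite{AMS} with our parameters.

\section{Posted Prices Guided by a Forecast}\label{sec:forecast}

The \emph{guided process} takes a set $L\subseteq[n]$ of users, a forecast $f_{ij}\ge0$, and positive numbers $\theta$, $V$ and $E$. Put $\eta=\eps/E$ and $\pi=\theta/(nm)^3$. Each good has a counter $\ell_j$, initially zero, and the price $p_j=\pi(1+\eta)^{\lceil\ell_j\rceil}$. For $i=1,\dots,n$:
\begin{enumerate}
\item If $i\in L$, she buys her demanded bundle $S_i$, and $\ell_j$ rises by one for each $j\in S_i$.
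\item Each $\ell_j$ is replaced by $\max\{0,\ell_j-f_{ij}\}$.
\item If $\sum_jp_j>\eta V$, all counters are reset to zero.
\end{enumerate}
Let $\Rev(I)$ be the total payment of the users in $I$. The resets give guarantees on every interval, whatever happened before it.

\begin{lemma}\label{lem:forecast}
Suppose $1/\eps\le n$, $3\le E\le n$, and $v_i(M)\le\theta\le V$ for all $i$. Let $I$ be an interval.
\begin{enumerate}
\item[(a)] The users in $I$ buy at most $\sum_{i\in I}f_{ij}+14\lambda E\,(1+\Rev(I)/V)$ units of good $j$.
\item[(b)] Let $x$ be a fractional allocation to the users with $\sum_{i\in I'}x_{ij}\le\sum_{i\in I'}f_{ij}+2E$ for all goods $j$ and intervals $I'$. Then the users in $I$ obtain total value at least $(1-4\eps)\sum_{i\in I}\val_i(x)-5V$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:omitted}.

\section{General Combinatorial Auctions}\label{sec:auction}

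\begin{theorem}[Full Efficiency without Noise]\label{thm:main}
There is an absolute constant $C$ with the following property. For every $\eps\in(0,1)$ and $B\ge(\eps^{-1}\log_2nm)^C$, there is a deterministic, truthful and individually rational auction with nonnegative payments whose allocation is always feasible and has welfare at least $(1-\eps)\opt^*$. Its number of value and demand queries, and their length, are polynomial in $n$, $m$ and the bit length of the values.
\end{theorem}

\begin{corollary}\label{cor:multi}
Suppose each bidder values at most $r$ units of each good, and good $j$ has $k_j\ge r\,(\eps^{-1}\log_2nmr)^{C'}$ units, for a suitable absolute constant $C'$. Then a deterministic truthful auction with polynomial communication obtains a $1-\eps$ fraction of the optimal welfare.
\end{corollary}

We describe an auction with welfare $(1-O(\eps))\opt^*$; rescaling $\eps$ gives the theorem. If $B\ge n$, everybody can have $M$ for free, so assume $n>B$.

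\paragraph{Parameters.}
Let $R=(nm)^{11}$ and $B_0=(1-2\eps)B$. Take $P_0$ and $N$ from Theorem~\ref{thm:blind} with $\rho=1/\lambda$. Then set, in order,
\begin{gather*}
P=P_0^{64},\qquad G=P/\eps,\qquad D=GPN,\qquad A=12D\lambda,\qquad Q=7DPA^2,\qquad \tau=\eps/Q,\\
E=\frac{B_0}{100Q\lambda^3},\qquad J=20D\lambda\,(B_0/E)^2,\qquad \delta=J^{-2},\qquad k=J^3 .
\end{gather*}
We have $J=\lambda^{O(1)}$, and we choose $C$ so that $B\ge J^4$. These choices give
\begin{equation}\label{eq:par}
\begin{gathered}
\frac{\delta B_0}{E}\le\min\Big\{\frac1{9J},\tau\Big\},\qquad 60GP\delta\le\tau,\qquad DJ\delta\le\frac12,\qquad 21\lambda\le\eps\delta B_0,\\
\frac{21\lambda}{k}\le\frac{\eps\delta}{P},\qquad \frac1k\le\min\{\delta,\tau\},\qquad k+\frac k\eps\le\eps B,\qquad 6\le E\le n .
\end{gathered}
\end{equation}
The order matters. The number $Q$ will bound the number of price processes in use, and it is fixed before the forecast accuracy $E$.

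\subsection{Samples and Estimates}

The objects in this subsection depend only on $n$, $m$, $B$ and $\eps$. Their existence is proved in Appendix~\ref{app:omitted}, and they can be found by exhaustive search.

\begin{lemma}\label{lem:samples}
There is a multiset $\F$ of at most $7(nm)^7$ subsets of $[n]$, called samples, such that each bidder lies in exactly a $\delta$ fraction of them. Moreover, for every $w\in[0,1]^n$, all but an $(nm)^{-4}$ fraction of the samples $F$ satisfy
\[
\Big|\sum_{i\in F}w_i-\delta\sum_iw_i\Big|\le\eps\delta\sum_iw_i+21\lambda .
\]
\end{lemma}

Such a sample is \emph{typical} for $w$. A \emph{table} is an array of numbers $x^F_{ij}\in[0,1]$, zero unless $i\in F$, with $\sum_ix^F_{ij}\le\delta B_0$ for all $F$ and $j$. Its \emph{mean} is $\bar x_{ij}=\frac1{\delta|\F|}\sum_Fx^F_{ij}$. Note that $\bar x_{ij}\le1$ and $\sum_i\bar x_{ij}\le B_0$.

For each \emph{slot} $\kappa\in[D]$, \emph{index} $r\in[R]$ and \emph{level} $a\in[A]$, we fix a tuple $\T(\kappa,r,a)$ of $J$ samples. An \emph{index vector} $\rr$ assigns to each slot an index $r_\kappa$ or a blank. Let $Z^\kappa_a$ be the union of the samples in $\T(\kappa,r_\kappa,a)$, empty for a blank slot, and let $Z_a=\bigcup_\kappa Z_a^\kappa$. The level of bidder $i$ under $\rr$ is the least $a$ with $i\notin Z_a$. Define
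\[
L_a(\rr)=(Z_1\cap\dots\cap Z_{a-1})\setminus Z_a,\qquad
L_a^\kappa(\rr)=(Z_1\cap\dots\cap Z_{a-1})\setminus\bigcup_{\kappa'\ne\kappa}Z_a^{\kappa'} ,
\]
where the empty intersection is $[n]$. Thus $L_a$ is the set of bidders of level $a$, and $L_a\subseteq L_a^\kappa\subseteq L_a\cup Z_a^\kappa$.

Given a table, a nonblank slot $\kappa$ estimates the mean on $L_a$ by
\[
\hat x_{ij}(\kappa,\rr,a)=\mathbf 1[i\in L^\kappa_a(\rr)]\cdot\frac1{\delta J}\sum_{F\in\T(\kappa,r_\kappa,a)}x^F_{ij}.
\]
Its error is
\[
\err(\kappa,r,a)=\max\Big|\sum_{i\in I}\hat x_{ij}(\kappa,\rr,a)-\sum_{i\in I\cap L_a(\rr)}\bar x_{ij}\Big| ,
\]
where the maximum is over goods $j$, intervals $I$, and index vectors $\rr$ with $r_\kappa=r$. An index $r$ is \emph{bad} for the table if $\err(\kappa,r,a)>E$ for some $\kappa$ and $a$.

\begin{lemma}\label{lem:pools}
The tuples can be chosen so that every bidder has a level in $[A]$ under every index vector, and every table has at most $R/\lambda$ bad indices.
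\end{lemma}

\subsection{The Auction}

We first define \emph{reference prices} for each bidder, as a function of the whole profile. The auction will try to reproduce them without her report.

\paragraph{Step 1: Top bidders.}
The \emph{top bidders} are the $k$ bidders with the largest $v_i(M)$, with ties broken by index. Let $\theta$ be the smallest of their values for $M$. In the remaining steps their valuations are replaced by zero. Let $W$ be the optimal fractional value for supply $B_0$ after this replacement. Let $U$ be $W$ plus the top bidders' original values for $M$. All remaining values are at most $\theta\le U/k$. The next steps assume $\theta>0$.

\paragraph{Step 2: A stable allocation.}
For each sample $F$, let $y^F$ be an optimal fractional allocation of supply $\delta B_0$ to the bidders in $F$, scaled down if necessary to have value at most $\delta W$. Put $x^0=\frac1{\delta|\F|}\sum_Fy^F$, a fractional allocation of supply $B_0$. The \emph{mass} of a set of bidders is the sum of their $\val_i(x^0)$.

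\paragraph{Step 3: Scales and blocks.}
Fix a binary tree of intervals with root $[n]$, singleton leaves, and depth $d=\lceil\log_2n\rceil$. Let $\sigma=2d/P$ and $\omega_g=(1+1/G)^g$ for $g\in\mathbb Z$. Call $g$ a \emph{scale} if $\omega_g$ lies in the window $[\sigma U,\ (1+1/G)^G\sigma U)$. There are exactly $G$ scales, and they satisfy $\omega_g\le3\sigma U$.

The \emph{blocks} of scale $g$ are the maximal nodes of mass at most $\omega_g$. Every leaf has mass at most $\theta<\omega_g$, and at most $d/\sigma=P/2$ nodes have mass above $\omega_g$. So the blocks partition $[n]$ and there are at most $P$ of them. Number them from left to right, and pad with empty blocks up to $P$.

Let $\gamma_g$ be the distance from $\omega_g$ to the nearest node mass or window endpoint. The \emph{clearance} of $g$ is $z_g=\min\{1,4G\gamma_g/\omega_g\}$. If $g$ is not a scale, put $\gamma_g=z_g=0$. At most $2(d+1)/\sigma\le2P$ nodes have mass $\sigma U/2$ or more. Each of these masses, and each endpoint, makes $z_g<1$ for at most one scale. Hence
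\begin{equation}\label{eq:clear}
\text{all but $4\eps G$ scales have } z_g=1 .
\end{equation}

\paragraph{Step 4: Economies and lists.}
Take the graph of Lemma~\ref{lem:ams} with $s=P_0$. For each scale $g$, identify its left vertices with the blocks. The \emph{economy} of a right vertex $e$ is the union of the blocks adjacent to $e$. For each sample $F$, compute an optimal fractional allocation of supply $\delta B_0$ to the bidders of $F$ in this economy, with the value of each block capped at $2\delta\omega_g$. These allocations form a table $X^{g,e}$. Their sum divided by $\delta|\F|$ is a fractional allocation $\bar x^{g,e}$ of supply $B_0$, in which each block has value at most $2\omega_g$.

Run the blind sampler on each of the induced matchings. The players are its edges, and the set of edge $(b,e)$ consists of the bad indices of $X^{g,e}$. This gives each edge a list $\Lambda^g(b,e)$ of $N$ indices. Since the matching is induced, block $b$ is absent from the economies of all its other edges. So, given $g$ and its blocks,
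\begin{equation}\label{eq:blind}
\Lambda^g(b,e)\text{ does not depend on the valuations in block } b .
\end{equation}

\paragraph{Step 5: Positions.}
Let $\nu_i=\frac1{GP}\sum_{g,e}z_g\val_i(\bar x^{g,e})$. The \emph{position} of bidder $i$ is $t_i=\frac1U\sum_{i'<i}\nu_{i'}\in[0,1)$. A number $y$ \emph{passes} for $i$ if $y\le t_i$.

\paragraph{Step 6: Reference prices.}
Identify the slots with triples $(g\bmod G,e,q)$, where $e\in[P]$ and $q\in[N]$. For bidder $i$, proceed as follows.
\begin{enumerate}
\item The \emph{score} of scale $g$ is $1-z_g$. For each scale whose score passes, let $b$ be the block of $i$. For all $e$ adjacent to $b$ and all $q$, put the $q$-th entry of $\Lambda^g(b,e)$ in slot $(g\bmod G,e,q)$. Leave the other slots blank. This is an index vector $\rr$. Let $a$ be the level of $i$ under $\rr$.
\item The \emph{score} of a nonblank slot $\kappa=(g\bmod G,e,q)$ is $\err(\kappa,r_\kappa,a)/E-1$, computed for the table $X^{g,e}$. Let $f=\frac1D\sum_\kappa\hat x(\kappa,\rr,a)$, summed over the slots whose scores pass, each with its own table.
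\item Let $V=\eps\omega_g/(\sigma Q)$, where $g$ is the least passing scale; one exists by~\eqref{eq:clear}. Run the guided process with users $L_a(\rr)$, forecast $f$, and parameters $\theta,V,E$.
\end{enumerate}
The prices and the purchase of bidder $i$ in this run are her \emph{reference prices} and \emph{reference bundle}. Note that $\theta\le\eps U/Q\le V\le3\eps U/Q$.

\paragraph{The menu of bidder $i$.}
Carry out Steps 1--6 for bidder $i$ on the profile $(0,v_{-i})$. She is \emph{turned away} if in this computation $\theta=0$, or if $t_i$ is within $2\tau$ of $1$ or of one of the scores examined in Step~6. Otherwise she is offered every bundle at the resulting item prices. In both cases she may instead buy $M$ at the $(k/\eps)$-th highest value for $M$ among the other bidders. She does so only if it is strictly better than her other options, which include buying nothing.

\medskip
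\noindent\textbf{Sketch of proof of Theorem~\ref{thm:main}.}
Truthfulness is immediate from the form of the menus. Appendix~\ref{app:main} establishes three further facts.

\textbf{Agreement.} Removing one bidder changes only a $\delta$ fraction of the samples, so it barely moves scores and positions. By~\eqref{eq:blind} it does not change her lists, and she lies in no sample of her own level. Unless she is a top bidder or is turned away, she therefore faces exactly her reference prices.

\textbf{Feasibility.} Positions increase with $i$, so at most $Q$ runs of the guided process are in use. Each follows a forecast verified against part of one common fractional allocation, and overshoots it only slightly.

\textbf{Welfare.} Most list entries are good and no block has much value, so the verified parts carry almost all of the value.

\begin{thebibliography}{99}\small
\bibitem{AFGHIS} G. Aggarwal, A. Fiat, A. Goldberg, J. Hartline, N. Immorlica, M. Sudan. Derandomization of auctions. STOC 2005.
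\bibitem{AD} S. Agrawal, N. Devanur. Fast algorithms for online stochastic convex programming. SODA 2015.
\bibitem{AMS} N. Alon, A. Moitra, B. Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. STOC 2012.
\bibitem{AAP} B. Awerbuch, Y. Azar, S. Plotkin. Throughput-competitive on-line routing. FOCS 1993.
\bibitem{AGG} Y. Azar, I. Gamzu, S. Gutner. Truthful unsplittable flow for large capacity networks. SPAA 2007.
\bibitem{AB} E. Azevedo, E. Budish. Strategy-proofness in the large. Review of Economic Studies, 2019.
\bibitem{BGN} Y. Bartal, R. Gonen, N. Nisan. Incentive compatible multi unit combinatorial auctions. TARK 2003.
\bibitem{BNW} O. Ben-Zwi, I. Newman, G. Wolfovitz. Hats, auctions and derandomization. Random Structures and Algorithms, 2015.
\bibitem{BKV} P. Briest, P. Krysta, B. V\"ocking. Approximation techniques for utilitarian mechanism design. STOC 2005.
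\bibitem{CT} R. Cole, Y. Tao. Large market games with near optimal efficiency. EC 2016.
\bibitem{DL} C. Dwork, J. Lei. Differential privacy and robust statistics. STOC 2009.
\bibitem{Erdos} P. Erd\H{o}s. On a problem in graph theory. Mathematical Gazette, 1963.
\bibitem{FILRS} M. Feldman, N. Immorlica, B. Lucier, T. Roughgarden, V. Syrgkanis. The price of anarchy in large games. STOC 2016; arXiv:1503.04755.
\bibitem{GSW} R. Ghuge, S. Singla, Y. Wang. Single-sample and robust online resource allocation. STOC 2025.
\bibitem{GH} A. Goldberg, J. Hartline. Competitiveness via consensus. SODA 2003.
\bibitem{GM} A. Gupta, M. Molinaro. How the experts algorithm can help solve LPs online. Mathematics of Operations Research, 2016.
\bibitem{HSV} J. Hartline, A. Shah, M. vonAllmen. Robust analysis of first-price auctions with large supply. arXiv:2611.10294, 2026.
\bibitem{HHRW} J. Hsu, Z. Huang, A. Roth, Z. S. Wu. Jointly private convex programming. SODA 2016.
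\bibitem{KTV} P. Krysta, O. Telelis, C. Ventre. Mechanisms for multi-unit combinatorial auctions with a few distinct goods. JAIR, 2015.
\bibitem{KV} P. Krysta, B. V\"ocking. Online mechanism design (randomized rounding on the fly). ICALP 2012.
\bibitem{LS} R. Lavi, C. Swamy. Truthful and near-optimal mechanism design via linear programming. FOCS 2005.
\bibitem{Newman} I. Newman. Private vs.\ common random bits in communication complexity. Information Processing Letters, 1991.
\bibitem{NS} N. Nisan, I. Segal. The communication requirements of efficient allocations and supporting prices. Journal of Economic Theory, 2006.
\bibitem{NRS} K. Nissim, S. Raskhodnikova, A. Smith. Smooth sensitivity and sampling in private data analysis. STOC 2007.
\bibitem{Qiu} F. Qiu. The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773, 2026.
\bibitem{Swinkels} J. Swinkels. Efficiency of large private value auctions. Econometrica, 2001.
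\end{thebibliography}

\appendix

\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $h=\lceil\sqrt N\rceil$, $u=sh$ and $K=8^u$. As in~\cite{Erdos}, there is a tournament on $[K]$ in which every set of at most $u$ vertices is beaten by a common vertex. Indeed, a random tournament fails with probability at most $K^u(1-2^{-u})^{K-u}<1$.

Attach to each vertex a list of $3s^3h$ independent uniform elements of $[N]$. Call a vertex \emph{skewed} for $X$ if more than a fraction $|X|/N+1/s$ of its list lies in $X$. By Hoeffding's inequality this has probability at most $e^{-6sh}$. The probability that some $X$ has $h$ skewed vertices is at most $2^NK^he^{-6sh^2}<1$. Fix lists for which no $X$ does.

Each player chooses a vertex that beats every vertex skewed for another player's set, and takes its list. Suppose two players both chose vertices skewed for their own sets. Then each of these two vertices beats the other, which is impossible.
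\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ams}]
Let $s=2^u$. Both sides of the graph are $[256]^{8u}$. Join $b$ and $e$ if they agree in fewer than $2u$ coordinates. The graph is regular, and the fraction of pairs not joined is at most $2^{8u}256^{-2u}\le1/s$.

Fewer than $2^{7u}$ binary vectors of length $8u$ have weight below $2u$. The greedy construction therefore gives a linear code of length $8u$, dimension $u$ and distance at least $2u$. A codeword $c$ acts on a pair $(b,e)$ by exchanging their coordinates in the support of $c$, giving $(b^c,e^c)$. This is a group action. It preserves the set of coordinates where the pair agrees, so it maps edges to edges.

For $c\ne0$, the vertex $b^c$ agrees with $e$ on the support of $c$, and so does $b$ with $e^c$. So neither of these pairs is an edge. If $(b,e)$ is an edge, it follows that $b^c\ne b$ and $e^c\ne e$. Hence the orbits of edges are induced matchings of size $s$.
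\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blind}]
Let $T=\lceil\log_2\log_2R\rceil$, and let $s$ be the least power of two with $s\ge4T/\rho$. Take the graph of Lemma~\ref{lem:ams}, with $P_0=s^{64}$ vertices on each side and degree $\Delta$. Its left vertices are the players.

For each round $t\le T$, each set $Y$ of players and each $b\in Y$, we define a list $\Lambda_t(b,Y)$. It has length $N_t$ and depends only on the sets of the players in $Y\setminus\{b\}$. Let $\Lambda_0(b,Y)$ list all of $[R]$.

For the next round, let $Y_e$ be the set of neighbors of $e$ in $Y$. Apply Lemma~\ref{lem:round} to the edges of each matching. If $b\in Y$, the set held by edge $(b,e)$ consists of the places in $\Lambda_t(b,Y_e)$ whose entries lie in $X_b$. If $b\notin Y$, it is empty. For $b\in Y$ the lemma selects a sublist of $\Lambda_t(b,Y_e)$. Let $\Lambda_{t+1}(b,Y)$ be the concatenation of these sublists over the $\Delta$ neighbors $e$ of $b$.

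The set held by another edge $(b',e')$ of the matching depends only on the players in $Y_{e'}$. This excludes $b$, because the matching is induced. So blindness is preserved. Also $N_{t+1}\le6s^{67}\sqrt{N_t}$, and therefore $N_T\le36s^{134}R^{2^{-T}}\le72s^{134}$.

Let $\rho_t(b,Y)$ be the fraction of $\Lambda_t(b,Y)$ that lies in $X_b$, and put
\[
\beta_t=\max_Y\sum_{b\in Y}\big(\rho_t(b,Y)-|X_b|/R\big).
\]
Then $\beta_0=0$. There are $P_0\Delta/s$ matchings, each with at most one exceptional edge, so
\[
\sum_{b\in Y}\rho_{t+1}(b,Y)\le\frac1\Delta\sum_e\sum_{b\in Y_e}\Big(\rho_t(b,Y_e)+\frac1s\Big)+\frac{P_0}s .
\]
Each $b\in Y$ lies in exactly $\Delta$ of the sets $Y_e$. Hence $\beta_{t+1}\le(P_0/\Delta)\beta_t+2P_0/s$. Since $(P_0/\Delta)^T\le(1-1/s)^{-T}\le2$, we get $\beta_T\le4TP_0/s\le\rho P_0$. The lists $\Lambda_T(b,[P_0])$ prove the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forecast}]
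The hypotheses give $m\pi\le\eta V/2$ and $nm\pi\le V$. At the start of each step, $\sum_jp_j\le\eta V$.

(a) A good is bought only at a price of at most $\theta$. So its counter never exceeds $1+\log_{1+\eta}(nm)^3\le7\lambda E$. A sale raises the price of a good by $\eta$ times the amount paid for it. Between two resets the total price rises from $m\pi$ to more than $\eta V$, so the revenue is at least $V/2$. Thus $I$ contains at most $1+2\Rev(I)/V$ resets. Each unit sold in $I$ is cancelled by the forecast, removed by a reset, or left on the final counter. This gives (a).

(b) Let $\phi(y)=\pi(1+\eta)^y$ and $\Phi(y)=\int_0^{\max\{y,0\}}\phi$. Fix a good $j$. Define a backlog $c$ that is zero at the start of $I$ and becomes $\max\{0,c+x_{ij}-f_{ij}\}$ at step $i$. By assumption, $0\le c\le2E$. Put $y=\ell_j-c$, and let $\xi\in\{0,1\}$ indicate a sale of $j$ at step $i$.

After the step, $y$ is at most $y+\xi-x_{ij}$, unless the new counter is zero, in which case $y$ is at most zero. Moreover $\phi(z)-\pi\le\Phi'(z)\le\phi(z)$ for $z\neq0$. So the increase of $\Phi(y)$ in the step is at most
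\[
\xi\,\phi(y+1)-x_{ij}\big(\phi(y-1)-\pi\big)\le(1+\eta)\,\xi p_j-(1+\eta)^{-2E-2}x_{ij}p_j+\pi ,
\]
where $p_j$ is the price at the start of the step.

Initially $\sum_j\Phi(\ell_j)\le\sum_j2p_j/\eta\le2V$. Sum over goods and over steps in $I$, and use $(1+\eta)^{2E+3}\le e^{3\eps}\le1+4\eps$. This shows that the cost of $x$ on $I$, at the prices offered, is at most $(1+4\eps)\Rev(I)+5V$.

Each user's utility is at least her value under $x$ minus her cost under $x$. So the total value obtained in $I$, which is utility plus revenue, is at least $\sum_{i\in I}\val_i(x)-4\eps\Rev(I)-5V$. Revenue is at most the value obtained, and (b) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:samples}]
Take $7(nm)^6$ independent partitions of $[n]$ into $1/\delta$ parts, placing each bidder uniformly at random. Let $\F$ consist of all their parts, and let $\beta=(nm)^{-5}$.

Fix a set $X$ of bidders. By Bernstein's inequality, a given partition has a part that is atypical for the indicator of $X$ with probability at most $(2/\delta)e^{-7\eps\lambda}\le\beta/2$. By Chernoff's bound, more than a $\beta$ fraction of the partitions have such a part with probability at most $e^{-7nm/6}<2^{-n}$. So some choice works for all $X$.

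A vector $w$ is the integral over $z\in[0,1)$ of the indicators of the sets $\{i:w_i>z\}$. At most $n$ distinct nonempty sets occur. A sample typical for all of them is typical for $w$, and $n\beta\le(nm)^{-4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pools}]
Draw every sample of every tuple independently and uniformly from $\F$. For fixed $\rr$ and $i$, the events $i\in Z_a$ are independent, and each has probability at most $DJ\delta\le1/2$. So the first property fails with probability at most $n(R+1)^D2^{-A}\le1/4$.

Rounding a table down to multiples of $\delta/n$ changes each error by at most $2\le E/3$. There are at most $\exp((nm)^9)$ rounded tables. Fix one, and fix $\kappa$, $r$ and $a$. Condition on the tuples of all other slots. We bound the probability that $\err(\kappa,r,a)>2E/3$.

First fix $\rr$ with $r_\kappa=r$, and fix $I$ and $j$. The set $L^\kappa_a(\rr)$ does not depend on $\T(\kappa,r,a)$. Given this set, $\sum_{i\in I}\hat x_{ij}$ is an average of $J$ independent variables in $[0,B_0]$ with mean $\sum_{i\in I\cap L^\kappa_a}\bar x_{ij}$. It deviates by more than $E/3$ with probability at most $2\exp(-\frac29J(E/B_0)^2)\le2e^{-4D\lambda}$.

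Next, suppose all $J$ samples of the tuple are typical for the $m$ vectors $(\bar x_{ij})_i$. Then $\sum_{i\in Z^\kappa_a}\bar x_{ij}\le3J\delta B_0\le E/3$ for every $j$. So replacing $L_a^\kappa$ by $L_a$ changes the mean by at most $E/3$.

A union bound shows that $\err(\kappa,r,a)>2E/3$ for some $a$ with probability at most
\[
A\big(2(R+1)^Dn^2m\,e^{-4D\lambda}+Jm(nm)^{-4}\big)\le\frac1{2n}.
\]
Under our conditioning these events are independent over $r$. So more than $R/n$ of them occur with probability at most $e^{-R/(6n)}$. Summed over all slots and rounded tables, this is less than $1/2$. Hence some choice has the first property and leaves every table with at most $DR/n\le R/\lambda$ bad indices.
\end{proof}

\section{General Combinatorial Auctions}\label{app:main}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Each menu is computed from the other bidders' valuations, and all prices are nonnegative. So the auction is truthful and individually rational. A menu requires $n$ value queries, $1+|\F|(1+GP)$ linear programs, and one run of the guided process. All prices have polynomial bit length. This proves the bound on queries. It remains to prove feasibility and the welfare bound.

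\paragraph{Basic Notation.}
Unprimed quantities refer to the true profile. Assume $\theta>0$ for now. The \emph{critical numbers} are $1$, the scores of all scales, and the slot scores for all choices of scale, edge $(b,e)$, list entry and level. There are at most $1+G+DPA\le2DPA$ of them. A bidder is \emph{safe} if $t_i$ is more than $4\tau$ away from every critical number.

\paragraph{Agreement.}
We first compare a bidder's menu with her reference prices.

\begin{lemma}\label{lem:agree}
Let $i$ be a bidder who is not a top bidder. If she is not turned away, she is offered her reference prices. If she is safe, she is not turned away.
\end{lemma}

\begin{proof}
Primes denote quantities computed from $(0,v_{-i})$. The top bidders and $\theta$ are unchanged, and $W-\theta\le W'\le W$.

\emph{Masses.} Only $\delta|\F|$ samples contain $i$, and for each of them $y^F$ has value at most $\delta W$ in both profiles. Every other $y^F$ changes only by scaling, and by at most $\delta\theta$ in value. So every mass changes by at most $2\delta W+\theta\le3\delta U$. The window endpoints move by at most $\theta$. Hence $|\gamma_g-\gamma_g'|\le3\delta U$.

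\emph{Clearances.} Put $\zeta=12GP\delta$. If $g$ is a scale in either profile, then $\sigma U/2\le\omega_g\le3\sigma U$. It follows that $|z_g-z'_g|\le\zeta$. If $\max\{z_g,z_g'\}>\zeta$, then $\max\{\gamma_g,\gamma'_g\}>3\delta U$. In that case $g$ is a scale in both profiles and has the same blocks in both.

\emph{Positions.} At most $2G$ values of $g$ contribute to $\nu$ or $\nu'$. Consider the vector $(z_g\val_{i'}(\bar x^{g,e}))_{i'}$. If $\max\{z_g,z_g'\}\le\zeta$, it changes by at most $2\zeta U$ in $\ell_1$ norm. Otherwise the blocks agree, and only the samples containing $i$ change their solutions. Each such solution has value at most $2P\delta\omega_g$. The change is then at most $\zeta U+4P\delta\omega_g\le2\zeta U$. Therefore $\|\nu-\nu'\|_1\le4\zeta U$, and $|t_i-t'_i|\le4\zeta+\theta/U\le5\zeta\le\tau$.

\emph{Scale scores.} Give the score $1$ to every $g$ that is not a scale. Then each difference between $t_i$ and a scale score changes by at most $2\tau$. Suppose that $i$ is safe or is not turned away. In either case $t_i'$ is more than $2\tau$ away from $1$ and from every primed scale score, and the same scales pass in both profiles. A passing scale has $z'_g>2\tau>\zeta$, so it has the same blocks in both. By~\eqref{eq:blind}, the lists of $i$'s block are the same. Hence her index vector $\rr$, her level $a$ and her parameter $V$ are the same.

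\emph{Slot scores.} Bidder $i$ lies in no sample of $\T(\kappa,r_\kappa,a)$, for any nonblank slot $\kappa$. So all the estimates appearing in $\err(\kappa,r_\kappa,a)$ are unchanged. For each good, the sum of the table's mean over any set of bidders changes by at most $\delta B_0\le\tau E$. Hence each slot score changes by at most $\tau$.

It follows that a safe bidder is not turned away. It also follows that a bidder who is not turned away has the same passing slots, and hence the same forecast, in both profiles. The two runs of the guided process then coincide up to her turn.
\end{proof}

\paragraph{Chains.}
Positions are nondecreasing in $i$. Cut $[n]$ at the block boundaries of all scales. For each critical number $y$, also cut wherever one of the comparisons $t_i\ge y-4\tau$, $t_i\ge y$ and $t_i>y+4\tau$ changes. This gives at most $7DPA$ intervals, called \emph{segments}. The bidders of a segment $I$ share an index vector $\rr$, and either all of them are safe or none is.

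A \emph{chain} is a nonempty set $I\cap L_a(\rr)$. The chains partition the bidders, and there are at most $Q$ of them. All members of a chain have the same run of the guided process, and they are exactly its users in $I$.

For this run, define a fractional allocation $x$ to its users by
\[
x_i=\frac1D\sum_{\text{passing slots }(g\bmod G,\,e,\,q)}\bar x^{g,e}_i\qquad\text{for }i\in L_a(\rr).
\]
A passing slot has error at most $2E$. So $x$ and the forecast differ by at most $2E$ on every good and interval. Let $x^*$ give each bidder her part of the allocation $x$ of her own chain. Then $x^*\le\frac1{GP}\sum_{g,e}\bar x^{g,e}$ coordinatewise, so $x^*$ has supply $B_0$.

\paragraph{Feasibility.}

\begin{lemma}\label{lem:feasible}
Each good lies in at most $(1-\eps)B$ reference bundles.
\end{lemma}

\begin{proof}
Let $Y$ be the largest number of reference bundles containing one good, and let $\alpha=\max\{1,Y/B_0\}$. Scaled by $1/\alpha$, the reference bundles form a fractional allocation of supply $B_0$. So their total value, and hence their total price, is at most $\alpha W\le\alpha U$.

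Sum Lemma~\ref{lem:forecast}(a) over the chains, using $V\ge\eps U/Q$. This gives
\[
Y\le B_0+2EQ+14\lambda E\Big(Q+\frac{\alpha Q}\eps\Big)\le B_0+\frac{30\lambda EQ}{\eps}\,\alpha\le B_0+\frac\eps2\max\{B_0,Y\}.
\]
Thus $Y\le(1+\eps)B_0\le(1-\eps)B$.
\end{proof}

By Lemma~\ref{lem:agree}, a bidder receives her reference bundle or nothing, unless she is a top bidder or uses the separate offer of $M$. There are $k$ top bidders, and at most $k/\eps$ bidders use that offer. Since $k+k/\eps\le\eps B$, the allocation is feasible.

\paragraph{Welfare.}

\begin{lemma}\label{lem:value}
The safe bidders have total value at least $W-O(\eps)U$ under $x^*$.
\end{lemma}

\begin{proof}
Let $x$ be any fractional allocation of supply $B_0$. Let $F$ be typical for the vectors $(x_{ij})_i$ and for $(\val_i(x)/\theta)_i$. Restrict $x$ to $F$ and divide it by $1+2\eps$. By~\eqref{eq:par}, the result has supply $\delta B_0$ and value at least $\delta(\val(x)-4\eps U)$.

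Suppose also that each block of scale $g$ has value at most $\omega_g$ under $x$, and that $F$ is typical for the restriction of $(\val_i(x)/\theta)_i$ to each block. Then the value of each block in the result is at most $(1+\eps)\delta\omega_g+21\lambda\theta\le2\delta\omega_g$. All but an $\eps$ fraction of the samples meet all of these conditions.

Applying this to an optimal allocation gives $\val(x^0)\ge W-5\eps U$. Now apply it to the restriction of $x^0$ to an economy. Each block belongs to at least a $1-\eps$ fraction of the economies. So for every scale $g$,
\[
\frac1P\sum_e\val(\bar x^{g,e})\ge W-11\eps U .
\]

A scale with $z_g=1$ passes for every bidder, and so does a slot whose index is not bad for its table. We count only these contributions to $x^*$, and there are three losses.

By~\eqref{eq:clear}, discarding the other scales loses at most $4\eps U$.

By Lemma~\ref{lem:pools} and Theorem~\ref{thm:blind}, the fraction of bad entries in $\Lambda^g(b,e)$, averaged over the edges, is at most $2/\lambda$. There are at most $P^2$ edges, and each block has value at most $2\omega_g$ in $\bar x^{g,e}$. So discarding the bad entries loses at most $(2/\lambda)\cdot P\cdot2\omega_g\le24dU/\lambda\le24\eps U$.

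Finally, the contribution counted for bidder $i$ is at most $\nu_i\le\theta$. The bidders within $4\tau$ of one critical number have total $\nu_i$ at most $8\tau U+\theta\le9\tau U$. So discarding the unsafe bidders loses at most $18DPA\,\tau U\le3\eps U$.
\end{proof}

Apply Lemma~\ref{lem:forecast}(b) to each safe chain. The additive terms sum to at most $15\eps U$. So the reference bundles of the safe bidders have total value at least $W-O(\eps)U$. Top bidders contribute nothing to this sum. By Lemma~\ref{lem:agree}, every other safe bidder receives her reference bundle or $M$, and $M$ is worth at least as much to her.

The $k/\eps$ highest values for $M$ sum to at most $U$, because $k/\eps\le B_0$. So the separate price of $M$ is at most $\eps U/k$. Each top bidder therefore obtains utility, and hence value, at least $v_i(M)-\eps U/k$. Altogether the welfare is at least $(1-O(\eps))U$, while $\opt^*\le U/(1-2\eps)$.

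If $\theta=0$, all bidders other than the top bidders have zero valuations and buy nothing. The top bidders can buy $M$ for free, so the outcome is feasible and optimal. This completes the proof of Theorem~\ref{thm:main}. \hfill$\blacksquare$

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
We may assume $k_j\le nr$. Let $B$ be the least supply for which Theorem~\ref{thm:main} applies with $nmr$ goods and accuracy $\eps/2$. Split good $j$ into $q_j=\lfloor k_j/B\rfloor$ varieties of $B$ units each. For large enough $C'$ we have $q_j\ge2r/\eps$. A bidder values a set of varieties according to the number of units of each original good that it contains.

Take an optimal allocation of the original market in which nobody has more than $r$ units of a good. Replace each bidder's units of good $j$ by a uniformly random set of that many distinct varieties. Each variety is then used at most $k_j/q_j\le(1+\eps/2)B$ times in expectation. So $\opt^*$ in the new market is at least the original optimum divided by $1+\eps/2$. Now apply Theorem~\ref{thm:main} to the new market.
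\end{proof}

\end{document}
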